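\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}^{n-1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}

\title[$p$-harmonic functions near $p=1$]
{$C^2$-regularity and the optimal smoothness of $p$-harmonic functions near $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35J92, 35B65; Secondary 35B53, 49Q05}
\keywords{$p$-Laplacian; optimal regularity; Liouville theorem; Simons cone}

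\begin{abstract}
We prove that $p$-harmonic functions are of class $C^2$, in every dimension, when $p$ is close to $1$. This establishes the scalar $C^1$-threshold conjecture of Behn, Diening and Nowak at the singular end of its range. For $n\ge8$ we also determine the limit of the optimal order of smoothness as $p\to1$. It equals $1+\gamma_n$, where $\gamma_n\in(1,2]$ is the decay rate of the slowest positive Jacobi field on a Simons-type cone. As a consequence, we obtain $W^{2,q}$-estimates for the singular $p$-Poisson equation with arbitrarily large $q$.
\end{abstract}

\maketitle

\section{\bf Introduction}

This paper concerns the optimal interior regularity of real-valued weak solutions to
\begin{equation}\label{eq}
-\dv(|Du|^{p-2}Du)=0\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\mr^n$ is open and $1<p<2$. Such $p$-harmonic functions are the local minimizers of $\int|Du|^p\,dx$. They are smooth where $Du\ne0$, and they belong to $C^{1,\beta}_{loc}$ for some small $\beta>0$ by the results of DiBenedetto \cite{Di}, Lewis \cite{Le} and Tolksdorf \cite{To}. The question is how smooth they are at critical points.

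In the plane, Iwaniec \& Manfredi \cite{IM} answered this question by the hodograph method. In particular, planar solutions are $C^2$ when $p<2$. Behn, Diening \& Nowak \cite[Conjecture 1.1(a)]{BDN} conjectured, as part of their \emph{$C^1$-threshold conjecture}, that
\begin{equation}\label{conj}
1<p<2\quad\Longrightarrow\quad u\in C^2(\Omega)
\end{equation}
in every dimension. For scalar solutions they proved this when $n=3$ and $p\ge\frac43$, and when $n=4$ and $p\ge\frac{200}{101}$. We are not aware of a result in the literature that gives \eqref{conj} near $p=1$ in any dimension $n\ge3$.

More is known for $p>2$. There the $C^{p'}$-conjecture has recently been proved, see \cite{LL,Cp}, and De Filippis, Kuusi \& Mingione \cite{DKM2} have deduced that $L^q$ data give $|Du|^{p-2}Du\in W^{1,q}_{loc}$ for all finite $q>2$. For $p<2$ this implication fails when $q$ is large \cite[Remark 1.7]{DKM1}, and one asks instead whether $D^2u\in L^q_{loc}$. Beir\~ao da Veiga \& Crispo \cite{BC} obtained such estimates for $p$ close to $2$, depending on $q$.

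Our aim is to settle these questions for $p$ near $1$, where the ellipticity ratio $1/(p-1)$ of \eqref{eq} blows up. For $n\ge8$ let
\begin{equation}\label{gamma}
\gamma_n:=\frac{n-3}{2}-\sqrt{\frac{(n-3)^2}{4}-(n-2)}.
\end{equation}
Thus $\gamma_8=2$, $\gamma_9=3-\sqrt2$, and $\gamma_n$ decreases to $1$. We show that
\begin{equation}\label{limit}
\lim_{p\to1}\ \sup\big\{\sigma:\text{ all $p$-harmonic functions in dimension $n$ are }C^\sigma_{loc}\big\}=1+\gamma_n.
\end{equation}
Since $\gamma_n>1$, this proves \eqref{conj} for $1<p<p_0(n)$ in every dimension. The number $p_0(n)$ comes from a compactness argument and is not explicit. We do not prove \eqref{conj} for the remaining values of $p$, and we do not treat systems.

Let us describe the proof. The main point is a Liouville theorem for entire solutions with $|Du|=O(|x|^\alpha)$, $\alpha<\gamma_n$. It is known that $p$-harmonic functions converge as $p\to1$ to functions of least gradient \cite{Ju}, whose level sets minimize area \cite{BDG}. This fact alone says nothing about growth, because every increasing function of a least gradient function again has least gradient. We therefore pass to the limit in the measures $|Du|^{p+m}dx$, with $m$ large. The limit is carried by disjoint area minimizing hypersurfaces, and the power $-1/m$ of its density is a supersolution of the Jacobi equation on almost every one of them (Lemma~\ref{lemjac}).

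If these hypersurfaces are not flat, the eigenvalue bound of Simons \cite{Ss} and Zhu \cite{Zh} forces $|Du|$ to grow at the rate $\gamma_n$. This decay mechanism for Jacobi fields is known in minimal surface theory, see Simon \cite{Si2} and Chodosh, Mantoulidis \& Schulze \cite{CMS}. If they are flat, the limit looks like that of an affine function, and the gradient may be arbitrarily small wherever it points in another direction. We show that this part of the gradient grows at least quadratically, however small it is (Lemma~\ref{lemflat}). For this we combine a Phragm\'en--Lindel\"of argument with the conservation of flux.

Two further devices are borrowed. Subsolutions built from the unit normal are familiar from Bernstein theorems such as \cite{EH}, and the Michael--Simon inequality was applied on level sets of solutions by Cabr\'e \cite{Ca}.

Section~\ref{secmain} contains the statements, and Section~\ref{secpre} collects known facts and two auxiliary lemmas. In Section~\ref{secgrad} we derive estimates with controlled dependence on $p$. Section~\ref{seccomp} compares level sets with minimal hypersurfaces. The main results are proved in Section~\ref{secproof}.

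\section{\bf Main result}\label{secmain}

We write $B_r(y)$ for the open ball of radius $r$ about $y$, $B_r=B_r(0)$ and $x=(x',x_n)$. The indicator function of $E$ is $1_E$. The letters $c$ and $C$ denote positive constants that may change from line to line. For $n\ge8$ the number $\gamma_n$ is given by \eqref{gamma}; it is the smaller root of $\gamma(n-3-\gamma)=n-2$. For $2\le n\le7$ we put $\gamma_n:=2$, and claim no optimality.

\begin{theorem}\label{thmliou}
Let $n\ge2$ and $0<\alpha<\gamma_n$. There exists $p_0=p_0(n,\alpha)\in(1,\frac32)$ such that, if $1<p<p_0$, every $p$-harmonic function on $\mr^n$ with $|Du(x)|=O(|x|^\alpha)$ as $|x|\to\infty$ is affine.
\end{theorem}

\begin{theorem}\label{thmreg}
Let $n\ge2$, $1<\alpha<\gamma_n$ and $1<p<p_0(n,\alpha)$. Then every weak solution to \eqref{eq} belongs to $C^{2,\alpha-1}_{loc}(\Omega)$. If $\Omega=B_2$, then
\[
\|D^2u\|_{C^{0,\alpha-1}(B_{1/4})}\le C\|Du\|_{L^p(B_2)}
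\]
for some $C=C(n,p,\alpha)$.
\end{theorem}

For $n\geq 8$ the number $\gamma_n$ cannot be increased in either theorem.

\begin{theorem}\label{thmsharp}
Let $n\ge8$ and $\alpha>\gamma_n$. For every $p>1$ sufficiently close to $1$ there is an even, nonconstant $p$-harmonic function on $\mr^n$ which is homogeneous of some degree $\kappa_p\in(1,1+\alpha]$.
\end{theorem}

\begin{remark}
Take $\alpha<3$ in Theorem~\ref{thmsharp}. By Theorem~\ref{thmliou} we have $2<\kappa_p<4$ for $p$ near $1$. An even function of such a degree is not a polynomial, so it is not of class $C^\sigma$ for any $\sigma>\kappa_p$. Together with Theorem~\ref{thmreg}, this proves \eqref{limit}.
\end{remark}

The Liouville theorem also yields second order Calder\'on--Zygmund estimates.

\begin{corollary}\label{cor}
Let $n\ge2$, $1<p<p_0(n,1)$ and $\frac{n}{2-p}\le q<\infty$. If $u\in W^{1,p}(B_2)$ is a weak solution to
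\begin{equation}\label{poisson}
-\dv(|Du|^{p-2}Du)=f
\end{equation}
with $f\in L^q(B_2)$, then $u\in W^{2,q}_{loc}(B_2)$ and, for some $C=C(n,p,q)$,
\[
\|D^2u\|_{L^q(B_{1/2})}\le C\Big(\|Du\|_{L^p(B_2)}+\|f\|_{L^q(B_2)}^{\frac1{p-1}}\Big).
\]
\end{corollary}

\section{Preliminaries}\label{secpre}

\subsection{Area minimizing boundaries}\ \\
By a \emph{minimizing boundary} we mean $\Sigma=\partial E:=\operatorname{spt}|D1_E|\neq\emptyset$, where $E$ minimizes perimeter in every ball of $\mr^n$. On its regular part $\reg\Sigma$, we denote by $N$ the inner unit normal of $E$ and by $A_\Sigma$ the second fundamental form.

We use the following standard facts, see \cite{Gi}. The singular set has dimension at most $n-8$. Minimizers are compact in $L^1_{loc}$; their perimeter measures and their boundaries converge as well, and the convergence is smooth near regular points of the limit. If $\Sigma$ is not a hyperplane, then its tangent cones at infinity are not hyperplanes. A minimizing boundary which lies in a half-space, or which is an entire Lipschitz graph, is a hyperplane.

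\begin{theorem}\label{thmknown}
Let $\Sigma=\partial E$ be a minimizing boundary.
\begin{itemize}
\item[(1)] {\rm(Bombieri \& Giusti \cite{BG})} The set $\reg\Sigma$ is connected. If $y\in\Sigma$ and $\varphi\ge0$ is superharmonic on $\reg\Sigma$, then
\[
R^{1-n}\int_{\Sigma\cap B_R(y)}\varphi\,d\cH\le C(n)\inf_{\reg\Sigma\cap B_R(y)}\varphi\quad\text{for all }R>0.
\]
\item[(2)] {\rm(Simon \cite{Si1})} If $\partial E'$ is a minimizing boundary with $E'\subset E$ and $\partial E'\cap\Sigma\ne\emptyset$, then $E'=E$.
\item[(3)] {\rm(Simons \cite{Ss}, Zhu \cite{Zh})} Let $\Sigma$ be a cone other than a hyperplane, and let $\lambda_0<n-2$. Then there are a smooth domain $U\Subset\reg\Sigma\cap\partial B_1$, a number $\lambda>\lambda_0$ and a function $\phi_1>0$ in $U$, vanishing on $\partial U$, with $\Delta_U\phi_1+|A_\Sigma|^2\phi_1=\lambda\phi_1$.
\end{itemize}
\end{theorem}

No condition on the singular set is needed in (1), since this set has zero capacity; compare \cite{Si1}. We also recall the Michael--Simon inequality \cite{MS}. If $n\ge4$, $S\subset\mr^n$ is a smooth hypersurface with mean curvature $H$, and $g\in C^1_c(S)$, then together with H\"older's inequality it gives
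\begin{equation}\label{ms}
\int_Kg^2\,d\cH\le C(n)\,\cH(K)^{\frac2{n-1}}\int_S\big(|\nabla_Sg|^2+H^2g^2\big)\,d\cH
\end{equation}
for every Borel set $K\subset S$.

\subsection{Gradient estimates for a fixed exponent}\ \\
If $u$ solves \eqref{poisson} in $B_2$ and $n<q\le\infty$, then
\begin{equation}\label{c1b}
\|Du\|_{C^{0,\beta}(B_1)}\le C\Big(\|Du\|_{L^p(B_2)}+\|f\|_{L^q(B_2)}^{\frac1{p-1}}\Big)
\end{equation}
with $\beta,C>0$ depending on $n,p,q$, see \cite{Di,Li}. Moreover, $|Du|^{p-2}Du\in W^{1,2}_{loc}$ for $p$-harmonic $u$, see \cite{CM}. We apply these results only with $p$ fixed.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lemcone}
Let $u$ be $p$-harmonic on $\mr^n$ and suppose that $D_eu\ge\frac12|Du|$ for some unit vector $e$. Then $u$ is affine.
\end{lemma}

\begin{proof}
The function $z=(D_eu)^{p-1}$ is a Lipschitz function of $V=|Du|^{p-2}Du$, so $z\in W^{1,2}_{loc}$. Where $Du\ne0$ we have $D_eV=BDz$ with
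\[
B=\frac1{p-1}\Big(\frac{|Du|}{D_eu}\Big)^{p-2}\Big(I+(p-2)\frac{Du\otimes Du}{|Du|^2}\Big).
\]
On $\{Du=0\}$ both $DV$ and $Dz$ vanish a.e., and we set $B=I$. Thus $z\ge0$ is an entire solution of the uniformly elliptic equation $\dv(BDz)=0$. It is constant by Moser's Harnack inequality. Hence $Du$ is bounded, and \eqref{c1b}, scaled to large balls, shows that $Du$ is constant.
\end{proof}

The next lemma is a version of the decay estimates in \cite{Si2,CMS}.

\begin{lemma}\label{lemdecay}
Let $n\ge8$, $0<\alpha<\gamma_n$, and let $\Sigma$ be a minimizing boundary. Let $\varphi\in L^1_{loc}(\reg\Sigma)$ be nonnegative, with
\begin{equation}\label{jacobi}
\Delta_\Sigma\varphi+|A_\Sigma|^2\varphi\le0\quad\text{on }\reg\Sigma
\end{equation}
in the sense of distributions. Suppose that, for all large $R$, we have $\varphi\ge cR^{-\alpha}$ on a subset of $\Sigma\cap B_R$ of area at least $cR^{n-1}$. Then $\Sigma$ is a hyperplane.
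\end{lemma}

\begin{proof}
We may assume that $0\in\Sigma$, and we take the superharmonic representative of $\varphi$. Put $\iota(R)=\inf_{\reg\Sigma\cap B_R}\varphi$. Theorem~\ref{thmknown}(1) gives $\iota(R)\ge cR^{-\alpha}$ for large $R$. Fix $\alpha<\alpha'<\gamma<\gamma_n$. Since $R^{\alpha'}\iota(R)\to\infty$, there are $R_l\to\infty$ with $\iota(rR_l)\ge\frac12r^{-\alpha'}\iota(R_l)$ for all $r\ge1$.

Along a subsequence, $\Sigma/R_l$ converges to a cone $\mathcal C$. The functions $\varphi(R_l\,\cdot)/\iota(R_l)$ are locally bounded in $L^1$ by Theorem~\ref{thmknown}(1). They therefore subconverge to a nonnegative solution $\varphi_\infty$ of \eqref{jacobi} on $\reg\mathcal C$ with $\varphi_\infty\ge\frac12|x|^{-\alpha'}$ for $|x|>1$. Being superharmonic, $\varphi_\infty$ lies in $W^{1,1}_{loc}$.

Suppose that $\mathcal C$ is not a hyperplane. Take $\phi_1$ from Theorem~\ref{thmknown}(3) with $\lambda_0=\gamma(n-3-\gamma)$, and set $y(r)=\int_U\varphi_\infty(r\,\cdot)\phi_1$. Since the outer normal derivative of $\phi_1$ is nonpositive, integration by parts gives
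\[
y''+\frac{n-2}ry'+\frac{\lambda_0}{r^2}y\le0\quad\text{on }(0,\infty).
\]
This says that $r^\gamma y$ is a concave function of $r^{-(n-3-2\gamma)}\in(0,\infty)$. A nonnegative concave function on $(0,\infty)$ is nondecreasing. As $2\gamma<n-3$, we get $y(r)\le y(1)r^{-\gamma}$ for $r\ge1$, which contradicts $y(r)\ge cr^{-\alpha'}$.
\end{proof}

\section{Gradient estimates for $p$-harmonic functions}\label{secgrad}

In this section and the next, $n\ge8$. Let $u$ be $p$-harmonic on $\mr^n$ with $s:=p-1\in(0,\frac12)$. Put $G=|Du|$ and $V=G^{p-2}Du$. On the open set $\{G>0\}$ define
\[
v=\log G,\qquad\nu=\frac{Du}{G},\qquad P=I-\nu\otimes\nu,\qquad\ba=P+s\,\nu\otimes\nu.
\]
Integrals containing these quantities are taken over $\{G>0\}$. We write $|X|_\ba^2=\ba X\cdot X$, so that $s|X|^2\le|X|_\ba^2\le|X|^2$, and $|D\nu|_\ba^2=\sum_i|D\nu^i|_\ba^2$. Let
\[
\cM z:=G^{-p}\dv(G^p\ba Dz).
\]

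\begin{lemma}\label{lemid}
On $\{G>0\}$ we have $\dv\nu=-s\,Dv\cdot\nu$, $\dv(G^p\ba)=2sG^pDv$ and
\begin{equation}\label{id}
\cM v=|D\nu|_\ba^2+|Dv|_\ba^2,\qquad\cM\nu=-|D\nu|_\ba^2\,\nu.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is $\dv(G^s\nu)=0$. Since $(\nu\cdot D)\nu=PDv$, we obtain
\[
G^{-p}\dv(G^p\ba)=p\,\ba Dv+(s-1)\big(PDv-s(Dv\cdot\nu)\nu\big)=2sDv.
\]
Differentiating \eqref{eq} gives $\dv\big(G^{p-2}\ba D(G\nu^i)\big)=0$, which expands to
\[
\cM\nu^i+(\cM v-|Dv|_\ba^2)\nu^i=0.
\]
Finally, $|\nu|=1$ implies $\nu\cdot\cM\nu=-|D\nu|_\ba^2$, and \eqref{id} follows.
\end{proof}

\begin{lemma}\label{lemcacc}
For $m\ge0$, $\eta\in C^1_c(\mr^n)$, $0\le\omega\in C^1_c(\mr^n)$ and $R>0$ we have
\begin{gather}
\int G^{p+m}\Big(|D\nu|_\ba^2+\frac{m+1}2|Dv|_\ba^2\Big)\eta^2\,dx\le\frac2{m+1}\int G^{p+m}|D\eta|^2\,dx,\label{cacc}\\
\int G^{p+m}\Big[\big(|D\nu|_\ba^2+(m+1)|Dv|_\ba^2\big)\omega+\ba Dv\cdot D\omega\Big]dx\le0,\label{boch}\\
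\sup_{B_R}G^{p+m}\le C(n)\,s^{-\frac n2}R^{-n}\int_{B_{2R}}G^{p+m}\,dx.\label{sup}
\end{gather}
\end{lemma}

\begin{proof}
Multiply the first equation in \eqref{id} by $G^{p+m}\chi(v)\omega$, where $\chi\ge0$ is nondecreasing and vanishes near $-\infty$. Integrate by parts and discard the nonnegative term containing $\chi'$. With $\omega=\eta^2$, Young's inequality and $\chi\uparrow1$ give \eqref{cacc}. Then \eqref{boch} follows by dominated convergence. By \eqref{cacc},
\[
\int|DG^{\frac{p+m}2}|^2\eta^2\,dx\le\frac4s\int G^{p+m}|D\eta|^2\,dx\quad\text{for every }m\ge0,
\]
and Moser's iteration yields \eqref{sup}.
\end{proof}

We next localize in the direction of the gradient. For $|e|=1$ and $0<\tau\le\frac1{100}$, set
\[
k_{e,\tau}(\nu):=\big(|\nu-e|-\tau\big)_+^{7/2}.
\]
It will be essential that the constant $\frac9{20}$ below is smaller than $\frac12$.

\begin{lemma}\label{lemsub}
Let $k=k_{e,\tau}(\nu)$ and $w=\log(Gk)$. Where $G>0$ and $k>0$,
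\begin{equation}\label{sub}
\cM w\ge\tfrac1{10}|Dv|_\ba^2-\tfrac9{20}|Dw|_\ba^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho=|\nu-e|$ and $X=D\rho/(\rho-\tau)=\frac27(Dw-Dv)$. From $\rho^2=2-2\nu\cdot e$ and \eqref{id} we get
\[
\rho\,\cM\rho=\Big(1-\frac{\rho^2}2\Big)|D\nu|_\ba^2-|D\rho|_\ba^2,\qquad|D\rho|_\ba^2\le\Big(1-\frac{\rho^2}4\Big)|D\nu|_\ba^2.
\]
If $\rho\ge8\tau$, then $\cM\rho\ge-\frac\rho4|D\nu|_\ba^2\ge-\frac27(\rho-\tau)|D\nu|_\ba^2$. If $\rho<8\tau$, then $\cM\rho\ge-\frac\rho2|D\rho|_\ba^2\ge-\frac1{20}(\rho-\tau)|X|_\ba^2$. In both cases,
\[
\cM w=\cM v+\frac72\Big(\frac{\cM\rho}{\rho-\tau}-|X|_\ba^2\Big)\ge|Dv|_\ba^2-\frac3{10}|Dw-Dv|_\ba^2.
\]
The last expression equals the right side of \eqref{sub} plus $\frac35|Dv+\frac12Dw|_\ba^2$.
\end{proof}

\begin{lemma}\label{lemweight}
Let $m\ge11$, and let $k,w$ be as in Lemma~\ref{lemsub}. Let $\eta$ be a bounded Lipschitz function of $(x,v(x))$ with compact support in $x$, and let $\phi(x)$ be smooth near this support. Put $Y=(Gk)^me^{-m\phi}$ and $Z=D(w-\phi)$. Then
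\begin{multline}\label{weight}
\int G^pY\eta^2\Big(|Z|_\ba^2+\frac1{20}|Dv|_\ba^2\Big)dx\\
\le\int G^pY\Big[\eta^2\Big(\ba:D^2\phi+\frac{19}{40}|D\phi|_\ba^2+20s|D\phi|^2\Big)+|D\eta|_\ba^2\Big]dx.
\end{multline}
\end{lemma}

\begin{proof}
The function $Y$ is $C^2$ on $\{G>0\}$, and $\cM Y=mY\big(\cM(w-\phi)+m|Z|_\ba^2\big)$. If $\eta$ is supported in $\{G>0\}$, integration by parts gives
\[
\int G^pY\eta^2\big(\cM w-\cM\phi+(m-1)|Z|_\ba^2\big)\,dx\le\int G^pY|D\eta|_\ba^2\,dx.
\]
We insert \eqref{sub} and the inequalities $\frac9{20}|Dw|_\ba^2\le\frac{19}{40}|D\phi|_\ba^2+9|Z|_\ba^2$ and
\[
\cM\phi=\ba:D^2\phi+2sDv\cdot D\phi\le\ba:D^2\phi+\tfrac1{20}|Dv|_\ba^2+20s|D\phi|^2.
\]
This proves \eqref{weight} for such $\eta$. In general we apply it to $\eta\chi(v/l)$, where $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. The extra terms vanish as $l\to\infty$, by \eqref{cacc}.
\end{proof}

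\section{Comparison with minimal hypersurfaces}\label{seccomp}

Fix $m\ge11$. Throughout this section $u_j$ is $p_j$-harmonic on $\mr^n$ and $p_j\to1$. We set
\[
\mu_j:=G_j^{p_j+m}\,dx,\qquad\mu_j^{e,\tau}:=k_{e,\tau}(\nu_j)^m\mu_j,
\]
and assume that
\begin{equation}\label{norm}
\mu_j(B_1)=1,\qquad\sup_j\mu_j(B_R)<\infty\quad\text{for every }R.
\end{equation}
We often drop the index $j$ from $u,p,s,G,v,\nu$. We pass to subsequences freely, and $o(1)$ refers to $j\to\infty$. Put $\vartheta=e^{-1/\sqrt s}$. This number is smaller than any power of $s$ for large $j$, while $\vartheta^s\to1$.

Since $|V_j|=G^s$, the estimate \eqref{sup} gives
\begin{equation}\label{flux}
\limsup_{j\to\infty}\,\sup_{B_R}|V_j|\le1\quad\text{for every }R.
\end{equation}
Hence $V_j$ converges weakly-$*$ in $L^\infty_{loc}$ to a divergence free field $V_\infty$ with $|V_\infty|\le1$. Let $\cF$ be the family of sets $E$ of locally finite perimeter that are calibrated by $V_\infty$, that is,
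\[
|D1_E|=\dv(1_EV_\infty).
\]
We call the nonempty boundaries $\partial E$, $E\in\cF$, \emph{leaves}, and we define
\[
\Gamma:=\{(x,N(x)):x\in\reg\partial E,\ E\in\cF\}\subset\mr^n\times\partial B_1.
\]

\begin{lemma}\label{lemleaves}
The family $\cF$ is compact in $L^1_{loc}$. Leaves are minimizing boundaries, and distinct members of $\cF$ have disjoint boundaries. If one leaf is a hyperplane, then all leaves are hyperplanes with the same inner normal.
\end{lemma}

\begin{proof}
Mollification shows that $|\dv(1_EV_\infty)|\le|D1_E|$ for every set of locally finite perimeter. Thus members of $\cF$ minimize perimeter, and $\cF$ is closed by lower semicontinuity, hence compact. The inequality
\[
|D1_{E\cap E'}|+|D1_{E\cup E'}|\le|D1_E|+|D1_{E'}|
\]
shows that $E,E'\in\cF$ implies $E\cap E',E\cup E'\in\cF$, and that equality holds. So a common point of $\partial E$ and $\partial E'$ lies on $\partial(E\cap E')$ or on $\partial(E\cup E')$, and Theorem~\ref{thmknown}(2) gives $E=E'$.

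A leaf disjoint from a hyperplane lies in a half-space, since it is connected. It is therefore a parallel hyperplane. Opposite normals are impossible, because neither a slab nor its complement minimizes perimeter.
\end{proof}

It follows that the union of the leaves is closed, and that the set $E\in\cF$ with $x\in\partial E$ depends continuously on $x$. In particular, near a regular point of one leaf, all leaves are smooth graphs close to it, and $\Gamma$ is a Borel set.

Let $E_t=\{u>t\}$ and $\Sigma_t=\{u=t,\ G>0\}$. By the coarea formula, for a.e.\ $t$ the set $E_t$ has locally finite perimeter and $D1_{E_t}=\nu\,\cH|_{\Sigma_t}$. We consider only such $t$. For them,
\begin{equation}\label{level}
\int_{\Sigma_t}G^s\eta\,d\cH=-\int_{E_t}V_j\cdot D\eta\,dx\quad\text{for all }\eta\in C_c^1(\mr^n).
\end{equation}
Hence $\cH(\Sigma_t\cap B_R\cap\{G\ge\vartheta^2\})\le C(R)$. For $\delta\ge\vartheta^2$ and measurable $T\subset\mr$, this gives
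\begin{equation}\label{vol}
|B_R\cap\{G\ge\delta,\ u\in T\}|\le C(R)\,\delta^{-1}|T|.
\end{equation}
We say that $t$ is \emph{good} if $\cH(\Sigma_t\cap B_{1/s}\cap\{G<\vartheta^2\})\le\vartheta$. By the coarea formula, the levels that are not good have measure at most $Cs^{-n}\vartheta$.

\begin{lemma}\label{lemgood}
Let $t_j$ be good for $u_j$. Along a subsequence, $E_{t_j}\to E\in\cF$ in $L^1_{loc}$, and
\begin{equation}\label{resh}
\int_{\Sigma_{t_j}}\psi(x,\nu)\,d\cH\to\int_{\partial E}\psi(x,N)\,d\cH\quad\text{for all }\psi\in C_c(\mr^n\times\partial B_1).
\end{equation}
If $|E\cap B_1(y)|=0$, then $|E_{t_j}\cap B_{1/2}(y)|\le C\vartheta$ for large $j$.
\end{lemma}

\begin{proof}
By \eqref{flux} and \eqref{level}, the perimeters are locally bounded, and for $\eta\ge0$ a limit $E$ satisfies
\[
\int\eta\,d|D1_E|\le\lim_j\int_{\Sigma_{t_j}}\eta\,d\cH=-\int_EV_\infty\cdot D\eta\,dx\le\int\eta\,d|D1_E|.
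\]
So $E\in\cF$, and \eqref{resh} follows from Reshetnyak's continuity theorem.

Put $z(r)=|E_{t_j}\cap B_r(y)|$. For large $j$, \eqref{level} gives $\cH(\Sigma_{t_j}\cap B_r(y))\le4z'(r)+\vartheta$ for a.e.\ $r<1$. The isoperimetric inequality then yields $c_nz^{1-1/n}\le5z'+\vartheta$. If $c_nz(\frac12)^{1-1/n}>2\vartheta$, then $(z^{1/n})'\ge c$ on $(\frac12,1)$. This is impossible for large $j$, since $z(1)\to0$.
\end{proof}

\begin{definition}
A sequence of continuous functions $f_j\ge0$ is \emph{admissible} in $B_R$ if $f_j$ vanishes on $\{G=0\}$, is $C^1$ on $\{G>0\}$, and
\[
\sup_j\int_{B_r}\big(f_j^2+|Df_j|_\ba^2+f_j^2|Dv|_\ba^2\big)\,dx<\infty\quad\text{for all }r<R.
\]
We then also call the measures $f_j^2\,dx$ admissible.
\end{definition}

By \eqref{cacc}, the measures $\mu_j$ are admissible in every ball. By \eqref{weight} with $\phi=0$, any multiples $c_j\mu_j^{e,\tau}$ with bounded mass in $B_R$ are admissible in $B_R$, however large the $c_j$ are. Sobolev's inequality shows that admissible functions satisfy
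\begin{equation}\label{sob}
\int_Kf_j^2\,dx\le Cs^{-1}|K|^{2/n}\quad\text{for }K\subset B_r,\ r<R.
\end{equation}

\begin{lemma}\label{lemtilt}
Let $f_j$ be admissible in $B_R$ and let $r<R$.
\begin{itemize}
\item[(1)] If $K_j\subset B_r\cap\{G\ge\vartheta^{1/2}\}$ are Borel sets with $\cH(K_j\cap\Sigma_t)\le\delta$ for all good $t$, then $\int_{K_j}f_j^2\,dx\le C\delta^{\frac2{n-1}}+o(1)$, with $C$ independent of $\delta$.
\item[(2)] Every weak limit on $B_R\times\partial B_1$ of the images of $f_j^21_{\{G\ge\vartheta^{1/2}\}}dx$ under $x\mapsto(x,\nu(x))$ is concentrated on $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By \eqref{vol}, the part of $K_j$ on levels that are not good has volume at most $Cs^{-n}\vartheta^{1/2}$. By \eqref{sob} it contributes $o(1)$. On each good level we apply \eqref{ms} to $g=\eta\chi(v)f_jG^{-1/2}$. Here $\eta\in C^1_c(B_R)$ equals $1$ on $B_r$, and $\chi$ is a cutoff with $|\chi'|\le1$ that vanishes near $-\infty$ and equals $1$ where $G\ge\vartheta^{1/2}$. Lemma~\ref{lemid} gives $H^2\le|Dv|_\ba^2$. We integrate in $t$ and use the coarea formula.

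(2) Let $Q\subset B_r\times\partial B_1$ be compact and disjoint from $\Gamma$. Choose compactly supported continuous functions $\psi_l\downarrow1_Q$, each equal to $1$ in an open neighborhood $O_l\subset B_r\times\partial B_1$ of $Q$. The functions $E\mapsto\int_{\partial E}\psi_l(x,N)\,d\cH$ are continuous on the compact set $\cF$ and decrease to $0$. Given $\delta>0$, Dini's theorem provides an $l$ for which this function is less than $\delta/2$ on $\cF$. By Lemma~\ref{lemgood}, the sets
\[
K_j=\{x:G\ge\vartheta^{1/2},\ (x,\nu)\in O_l\}
\]
satisfy the hypothesis of (1) for large $j$. So the limit measure of $Q$ is at most $C\delta^{2/(n-1)}$, and hence zero.
\end{proof}

We have $\mu_j(B_R\cap\{G<s\})\to0$. Therefore $\mu_j$ converges weakly to a measure $\mu$, with $\mu(\overline{B_1})\ge1$, that is concentrated on the regular points of the leaves, and
\begin{equation}\label{young}
\int\psi(x,\nu)\,d\mu_j\to\int\psi(x,N)\,d\mu\quad\text{for all }\psi\in C_c(\mr^n\times\partial B_1).
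\end{equation}
We disintegrate $\mu$ along the leaves as $\mu=\int_\cF\mu_E\,d\pi(E)$, where $\pi\ne0$ and $\mu_E\ne0$ is concentrated on $\reg\partial E$.

\begin{lemma}\label{lemjac}
For $\pi$-a.e.\ $E$ we have $\mu_E=\varphi^{-m}\,\cH|_{\Sigma}$, where $\Sigma=\partial E$ and $\varphi\in L^1_{loc}(\reg\Sigma)$ is a positive function satisfying \eqref{jacobi}.
\end{lemma}

\begin{proof}
We first pass to the limit. By \eqref{cacc}, the fields $\ba Dv$ and $\ba D\nu^i$ are locally bounded in $L^2(\mu_j)$, and $sDv\to0$ locally in $L^2(\mu_j)$. So there are $\bb,A^i\in L^2_{loc}(\mu)$ with $\ba Dv\,\mu_j\rightharpoonup\bb\mu$ and $\ba D\nu^i\mu_j\rightharpoonup A^i\mu$. The lifts of these measures to $\mr^n\times\partial B_1$ have limits that are absolutely continuous with respect to the limit in \eqref{young}. Hence $\psi(\nu)\ba Dv\,\mu_j\rightharpoonup\psi(N)\bb\mu$ for continuous $\psi$. In particular, $\bb\cdot N=0$.

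For $X\in C^1_c(\mr^n;\mr^n)$ and $g\in\{1,\nu^i\}$, Lemma~\ref{lemid} and integration by parts give
\[
\int\big[g\,\ba:DX+X\cdot\ba Dg+gX\cdot(m\,\ba Dv+2sDv)\big]\,d\mu_j=0.
\]
Write $P_N=I-N\otimes N$. We let $j\to\infty$ here and in \eqref{boch}, using lower semicontinuity, and obtain
\begin{gather}
\int(P_N:DX+m\,\bb\cdot X)\,d\mu=0,\label{la}\\
\int\big[N^i(P_N:DX+m\,\bb\cdot X)+A^i\cdot X\big]\,d\mu=0,\label{lb}\\
\int\Big[\Big(\sum_i|A^i|^2+(m+1)|\bb|^2\Big)\omega+\bb\cdot D\omega\Big]d\mu\le0\quad\text{for }\omega\ge0.\label{lc}
\end{gather}

Next we restrict these relations to single leaves. In a small neighborhood $O$ of a regular point, the leaves are disjoint minimal graphs $x_n=g_E(x')$ with uniformly bounded derivatives on a larger disc. The difference of two such functions has a sign and solves a linear elliptic equation. Harnack's inequality and the interior gradient estimate give $|D(g_E-g_{E'})|\le C|g_E-g_{E'}|$. Thus, for fixed $E'$, the function $d=x_n-g_{E'}(x')$ satisfies $|P_NDd|\le C|d|$ on the leaves in $O$.

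Multiply a test function supported in $O$ by $\chi(\pm d/\epsilon)$, where $\chi$ is a smooth step from $0$ to $1$ on $[0,1]$. Only tangential derivatives of test functions occur in \eqref{la}--\eqref{lc}. So the additional terms are bounded by
\[
C\int_{O\cap\{0<|d|<\epsilon\}}(1+|\bb|)\,d\mu,
\]
which tends to $0$ with $\epsilon$. The same holds for $1-\chi$ and for products of two such factors. Hence \eqref{la}--\eqref{lc} hold in $O$ for the restriction of $\mu$ to any interval of leaves. Using countably many neighborhoods and test functions, we conclude that they hold on $\reg\partial E$ with $\mu_E$ in place of $\mu$, for $\pi$-a.e.\ $E$.

Fix such an $E$ and take $X$ tangent to $\Sigma$. By \eqref{la}, $\mu_E=F\,\cH|_\Sigma$ with $F\in W^{1,1}_{loc}(\reg\Sigma)$ and $\nabla_\Sigma F=mF\bb$. Then \eqref{lb} gives $P_NA^i=\nabla_\Sigma N^i$ a.e.\ on $\{F>0\}$. So \eqref{lc} implies
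\[
\Delta_\Sigma F\ge m|A_\Sigma|^2F+\frac{m+1}m\,\frac{|\nabla_\Sigma F|^2}F1_{\{F>0\}}.
\]
In particular $F$ is nonnegative and subharmonic, so it is locally bounded and in $W^{1,2}_{loc}$. By the chain rule, $\varphi_\epsilon=(F+\epsilon)^{-1/m}$ satisfies
\[
\Delta_\Sigma\varphi_\epsilon+\frac F{F+\epsilon}|A_\Sigma|^2\varphi_\epsilon\le0.
\]
These superharmonic functions increase to $\varphi=F^{-1/m}\not\equiv\infty$ as $\epsilon\downarrow0$. Since $\reg\Sigma$ is connected, $\varphi$ is superharmonic and locally integrable. Thus $F>0$ a.e., and \eqref{jacobi} follows in the limit.
\end{proof}

The last lemma of this section treats flat leaves. Its conclusion does not depend on how small $\mu_j^{e,\tau}$ is compared with $\mu_j$.

\begin{lemma}\label{lemflat}
Suppose that all leaves are hyperplanes with inner normal $e_n$. Let $|e-e_n|<\tau\le\frac1{100}$, and assume that $\mu_j^{e,\tau}(B_1)>0$ for all $j$. Then there is $c>0$ such that
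\[
\liminf_{j\to\infty}\frac{\mu_j^{e,\tau}(B_{3R})}{\mu_j^{e,\tau}(B_1)}\ge cR^{2m}\quad\text{for every }R\ge1.
\]
\end{lemma}

\begin{proof}
Fix $R$ and put $\bar\mu=\mu_j^{e,\tau}/\mu_j^{e,\tau}(B_1)$; we use the same symbol for its density. We may assume that $\bar\mu(B_{3R})$ converges to the lower limit $\Theta$ in question, and that $\Theta<\infty$. Then $\bar\mu$ is admissible in $B_{3R}$. Where $\bar\mu>0$, we have
\begin{equation}\label{away}
|\nu-e_n|\ge\tau_0:=\tau-|e-e_n|>0.
\end{equation}
Therefore Lemma~\ref{lemtilt}(2) gives
\begin{equation}\label{tiny}
\bar\mu(B_1\cap\{G\ge\vartheta^{1/2}\})\to0.
\end{equation}

\vspace{0.2cm}\textit{Step 1. Localization to a half-space.}\ \\
Let $T_j$ be the set of good $t$ with $\cH(\Sigma_t\cap B_1)\ge\delta$. If $\delta$ is small, then Lemma~\ref{lemtilt}(1) and \eqref{norm} give $\mu_j(B_1\cap\{G\ge s,\ u\in T_j\})\ge\frac12$ for large $j$. By \eqref{sob} and \eqref{vol}, $|T_j|\ge cs^{1+n/2}$. Choose $t_j,t_j'\in T_j$ with $t_j'-t_j\ge2s^n$. By Lemma~\ref{lemgood}, $E_{t_j}\to\{x_n>d\}$ and $E_{t_j'}\to\{x_n>d'\}$ with $|d|,|d'|\le1$.

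One of the sets $\{u\ge t_j+s^n\}$ and $\{u\le t_j'-s^n\}$ carries at least half of $\bar\mu(B_1)$. The substitution $u(x)\mapsto-u(-x)$ exchanges the two cases, so we assume the first. The last assertion of Lemma~\ref{lemgood} and \eqref{sob} give
\begin{equation}\label{half}
\bar\mu\big(B_{2R}\cap\{u>t_j,\ x_n\le-2\}\big)\to0.
\end{equation}
Let $\eta=\eta_0(x)\eta_1(x_n)h(u)\chi(v)$, with Lipschitz cutoffs taking values in $[0,1]$ such that
\begin{itemize}
\item $\eta_0=1$ on $B_R$, $\eta_0=0$ outside $B_{2R}$, and $|D\eta_0|\le1$;
\item $\eta_1=1$ on $[-2,\infty)$, $\eta_1=0$ on $(-\infty,-3]$, and $|\eta_1'|\le1$;
\item $h=1$ on $[t_j+s^n,\infty)$, $h=0$ on $(-\infty,t_j]$, and $|h'|\le s^{-n}$;
\item $\chi=1$ where $G\le\vartheta^{1/2}$, $\chi=0$ where $G\ge\vartheta^{1/4}$, and $|\chi'|\le4\sqrt s$.
\end{itemize}
For $\epsilon\in(0,1)$ to be chosen, put $\zeta=x_n+7+\epsilon\sqrt{1+|x|^2}$. On $\{x_n\ge-3\}$,
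\[
\zeta\ge\max\{1,|x_n-d|,\epsilon|x|\},\qquad|D\zeta-e_n|\le\epsilon,\qquad\zeta|D^2\zeta|\le C\epsilon.
\]
In the rest of the proof, $c$ and $C$ depend only on $n,m,\tau_0$. Define
\[
F=\zeta^{-2m-2}\eta^2\bar\mu,\qquad M=\int F\,dx,\qquad I=\int\zeta^{-2m}|D\eta|_\ba^2\,d\bar\mu.
\]
Then $c\le M\le\Theta+1$ for large $j$, by \eqref{tiny}. In $I$, the derivative of $\eta_1$ contributes $o(1)$ by \eqref{half}. So does that of $h$, because $s^{-n}\vartheta^{1/4}\to0$, and that of $\chi$, by admissibility. Hence
\begin{equation}\label{I}
I\le C(\epsilon R)^{-2m}\Theta+o(1).
\end{equation}
It suffices to find $\epsilon=\epsilon(n,m,\tau_0)$ such that $I>\epsilon M$ for large $j$. Suppose instead that $I\le\epsilon M$ along a subsequence.

\vspace{0.2cm}\textit{Step 2. The gradient points in the direction $-e_n$.}\ \\
We apply \eqref{weight} with $\phi=2\log\zeta$. Since
\[
\ba:D^2\phi+\tfrac{19}{40}|D\phi|_\ba^2=\zeta^{-2}\big(2\zeta\,\ba:D^2\zeta-\tfrac1{10}|D\zeta|_\ba^2\big),
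\]
we obtain, for large $j$,
\begin{equation}\label{pl}
\int F\big(\zeta^2|Z|_\ba^2+\zeta^2|Dv|_\ba^2+|D\zeta|_\ba^2\big)\,dx\le C\epsilon M.
\end{equation}
By \eqref{away}, we have $1+\nu^n=|Pe_n|^2/(1-\nu^n)\le C(|D\zeta|_\ba^2+\epsilon^2)$ where $F>0$. Thus
\begin{equation}\label{down}
\int F\nu^n\,dx\le-M+C\epsilon M.
\end{equation}

\vspace{0.2cm}\textit{Step 3. Conservation of flux.}\ \\
Consider the compactly supported field $W=F\nu=(F/G)Du\in W^{1,1}(\mr^n)$, and put $\Xi=(D_iW^n-D_nW^i)_{i<n}$. Then $|\Xi|\le G|PD(F/G)|$. Up to an additive constant,
\[
\log(F/G)=sv+m(w-\phi)-2\log\zeta+2\log\eta.
\]
The Cauchy--Schwarz inequality, \eqref{pl} and $I\le\epsilon M$ now give
\begin{equation}\label{curl}
\int\zeta|\Xi|\,dx\le C\sqrt\epsilon\,M.
\end{equation}
Define $\Phi(x)=\int_{-\infty}^{x_n}W^n(x',t)\,dt$ for $x_n<d$, and $\Phi(x)=-\int_{x_n}^\infty W^n(x',t)\,dt$ for $x_n>d$. This function has bounded support, and
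\[
\int_{\{x_n\ne d\}}|W-D\Phi|\,dx\le\int|x_n-d|\,|\Xi|\,dx\le C\sqrt\epsilon\,M.
\]
Let $g(x')=\int_\mr W^n(x',t)\,dt$. Since $V_j\cdot W\ge0$ and $\dv V_j=0$, we deduce from \eqref{flux} that
\begin{equation}\label{homot}
0\le\int V_j\cdot W\,dx\le\int_{\mr^{n-1}}g(x')V_j^n(x',d)\,dx'+C\sqrt\epsilon\,M.
\end{equation}

The half-space $\{x_n>d\}$ belongs to $\cF$. Hence, for $\psi\in C^1_c(\mr^n)$,
\[
\int_{\{x_n=d\}}V_j^n\psi\,dx'=-\int_{\{x_n>d\}}V_j\cdot D\psi\,dx\to\int_{\{x_n=d\}}\psi\,dx'.
\]
Together with \eqref{flux}, this shows that $V_j^n(\cdot,d)\to1$ in $L^r_{loc}$ for every $r<\infty$. The functions $g$ have supports in a fixed ball, and $\|Dg\|_{L^1}\le\|\Xi\|_{L^1}$ is bounded by \eqref{curl}. So they are bounded in $L^{\frac{n-1}{n-2}}$. Therefore the $dx'$-integral in \eqref{homot} equals $\int F\nu^n\,dx+o(1)$. By \eqref{down},
\[
0\le-M+C\sqrt\epsilon\,M+o(1),
\]
which is false for small $\epsilon=\epsilon(n,m,\tau_0)$. Thus $I>\epsilon M$ for large $j$, and \eqref{I} gives $\Theta\ge cR^{2m}$.
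\end{proof}

\section{$C^{2,\alpha-1}$-estimates}\label{secproof}

\subsection{Proof of Theorem \ref{thmliou}}\ \\
By adding dummy variables we may assume that $n\ge8$. Suppose that there are $p_j\to1$ and nonaffine entire $p_j$-harmonic functions $u_j$ with $|Du_j|=O(|x|^\alpha)$. We reach a contradiction in three steps.

\vspace{0.2cm}\textit{Step 1. Choice of the scale.}\ \\
Fix $\alpha<\alpha_1<\gamma_n\le2$, and $m\ge11$ with $n+\alpha(m+2)<m\alpha_1$. Let $\mathcal N$ be a finite set of unit vectors such that every unit vector is within distance $\frac1{200}$ of $\mathcal N$. Let $\mathcal T\subset(\frac1{200},\frac1{100})$ be a set of $J$ numbers, where $J$ is so large that
\begin{equation}\label{J}
2(J-\#\mathcal N)>\alpha_1(J+1).
\end{equation}
Define
\[
\mathcal D_{j,\tau}(R)=\min_{e\in\mathcal N}\mu_j^{e,\tau}(B_R),\qquad\Pi_j(R)=\Big(\mu_j(B_R)\prod_{\tau\in\mathcal T}\mathcal D_{j,\tau}(R)\Big)^{\frac1{J+1}}.
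\]
By Lemma~\ref{lemcone}, none of the measures $\mu_j^{e,\tau}$ is zero. So the continuous function $R^{-m\alpha_1}\Pi_j(R)$ is positive for large $R$. It tends to $0$ at infinity, and hence attains a positive maximum on $[1,\infty)$. After a dilation and a multiplication of $u_j$ by a constant, we have
\begin{equation}\label{scale}
\mu_j(B_1)=1,\qquad0<\Pi_j(R)\le R^{m\alpha_1}\Pi_j(1)\quad\text{for all }R\ge1.
\end{equation}
All factors of $\Pi_j$ are nondecreasing, so $\mu_j(B_R)\le R^{m\alpha_1(J+1)}$ for $R\ge1$. Thus \eqref{norm} holds and Section~\ref{seccomp} applies. By Lemma~\ref{lemleaves}, either all leaves are hyperplanes or none is.

\vspace{0.2cm}\textit{Step 2. Flat leaves.}\ \\
Suppose that all leaves are hyperplanes, and choose coordinates in which their inner normal is $e_n$. At least $J-\#\mathcal N$ of the numbers $\tau\in\mathcal T$ differ from all the distances $|e-e_n|$, $e\in\mathcal N$. Fix such a $\tau$ and let $R\ge1$. The constants below do not depend on $R$.

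If $e\in\mathcal N$ and $|e-e_n|<\tau$, Lemma~\ref{lemflat} gives $\mu_j^{e,\tau}(B_{3R})\ge cR^{2m}\mathcal D_{j,\tau}(1)$ for large $j$. There is at least one such vector, say $e'$. If instead $|e-e_n|>\tau$, then $k_{e,\tau}(e_n)>0$, and \eqref{young} gives
\[
\mu_j^{e,\tau}(B_{4R})\ge c\,\mu_j(B_{3R})\ge c\,\mu_j^{e',\tau}(B_{3R})\quad\text{for large }j.
\]
Hence $\mathcal D_{j,\tau}(4R)\ge cR^{2m}\mathcal D_{j,\tau}(1)$ for large $j$. Inserting this into \eqref{scale}, we find
\[
cR^{2m(J-\#\mathcal N)}\le(4R)^{m\alpha_1(J+1)}\quad\text{for all }R\ge1,
\]
which contradicts \eqref{J}.

\vspace{0.2cm}\textit{Step 3. Curved leaves.}\ \\
Suppose that no leaf is a hyperplane. Since $\mathcal D_{j,\tau}(R)\le C\mu_j(B_R)$, we have $\Pi_j(1)\le C$ and $\min_\tau\mathcal D_{j,\tau}(R)\le C\Pi_j(R)\le CR^{m\alpha_1}$. By \eqref{young}, for each $l\in\mathbb N$ there is a function $k_l=k_{e_l,\tau_l}$ with
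\[
\int_{B_{2^l}}k_l(N)^m\,d\mu\le C2^{lm\alpha_1}.
\]
We multiply by $2^{-l(m\alpha_1+1)}$, sum over $l$ and disintegrate. By Lemma~\ref{lemjac}, there are a leaf $\Sigma$ and a positive function $\varphi$ satisfying \eqref{jacobi} such that
\begin{equation}\label{leafgrowth}
\int_{\Sigma\cap B_{2^l}}k_l(N)^m\varphi^{-m}\,d\cH\le C2^{l(m\alpha_1+1)}\quad\text{for all }l.
\end{equation}
For large $l$, the part of $\Sigma\cap B_{2^l}$ where $|N-e_l|\ge\frac1{10}$ has area at least $c2^{l(n-1)}$. Otherwise a tangent cone at infinity would have $|N-e|\le\frac1{10}$ for some $e$; it would be a Lipschitz graph, hence a hyperplane. On this part $k_l(N)\ge c$. So \eqref{leafgrowth} and Chebyshev's inequality give $\varphi\ge c2^{-l\alpha_1}$ on at least half of it. By Lemma~\ref{lemdecay}, $\Sigma$ is a hyperplane. This contradiction completes the proof.\qed

\subsection{Proofs of Theorem \ref{thmreg} and Corollary \ref{cor}}\ \\
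We use an exit radius that separates the degenerate scales from the nondegenerate ones. This alternative is classical, see \cite{Di}, and it is used in a similar way in \cite{BDN,DKM2}. For Theorem~\ref{thmreg} take $f=0$ and $q=\infty$, and for Corollary~\ref{cor} take $\alpha=1$. In both cases $1-\frac nq\ge(p-1)\alpha$. By \eqref{c1b} and homogeneity, we may assume that $\|Du\|_{L^\infty(B_1)}\le1$ and $\|f\|_{L^q(B_1)}\le1$. For $x\in B_{1/2}$ let
\[
\varrho(x)=\max\Big\{r\in[0,\tfrac14]:\ \max_{|y-x|\le r}|Du(y)-Du(x)|+r^\alpha\le\tfrac12|Du(x)|\Big\}.
\]
We claim that
\begin{equation}\label{decay}
\sup_{B_r(x)}|Du|\le Cr^\alpha\quad\text{whenever }r>0\text{ and }\varrho(x)\le r\le\tfrac12.
\end{equation}
If not, there are solutions $u_l$, points $x_l$ and radii $r_l\ge\varrho_l(x_l)$ such that $M_l:=r_l^{-\alpha}\sup_{B_{r_l}(x_l)}|Du_l|\to\infty$. By increasing $r_l$, we may assume that it maximizes this quotient on $[r_l,\frac12]$. Then $r_l\to0$. The functions
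\[
\tilde u_l(y)=\frac{u_l(x_l+r_ly)-u_l(x_l)}{M_lr_l^{1+\alpha}}
\]
solve \eqref{poisson} with data of $L^q$-norm at most $M_l^{1-p}$. They satisfy $\sup_{B_R}|D\tilde u_l|\le R^\alpha$ for $1\le R\le\frac1{2r_l}$, with equality for $R=1$. Since $\varrho_l(x_l)\le r_l<\frac14$,
\[
|D\tilde u_l(0)|\le2\sup_{B_1}|D\tilde u_l-D\tilde u_l(0)|+2M_l^{-1}.
\]
By \eqref{c1b}, a subsequence converges in $C^1_{loc}$ to an entire $p$-harmonic function whose gradient is $O(|y|^\alpha)$. The last inequality and the normalization show that the limit is not affine. This contradicts Theorem~\ref{thmliou} and proves \eqref{decay}.

Now let $Du(x)\ne0$, so that $\varrho=\varrho(x)>0$. The function
\[
\tilde u(y)=\frac{u(x+\varrho y)-u(x)}{\varrho|Du(x)|}
\]
has gradient within $\frac12$ of a unit vector in $B_1$. It solves \eqref{poisson} there with data of $L^q$-norm at most $(\varrho^\alpha/|Du(x)|)^{p-1}\le1$. In this range of gradients the equation is smooth and uniformly elliptic. By \eqref{c1b} and the linear theory \cite{GT}, $\tilde u$ is bounded in $C^3(B_{1/2})$ if $f=0$, and in $W^{2,q}(B_{1/2})$ if $q<\infty$. Also, $|Du(x)|\le C\varrho^\alpha$ by \eqref{decay}.

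In the setting of Theorem~\ref{thmreg}, we get $|D^3u|\le C\varrho^{\alpha-2}$ in $B_{\varrho/2}(x)$. For $r\le\varrho/2$, the map $Du$ therefore differs on $B_r(x)$ from its first order Taylor polynomial by at most $Cr^2\varrho^{\alpha-2}\le Cr^\alpha$. For $\varrho/2<r\le\frac14$, including the case $\varrho=0$, we have $|Du|\le Cr^\alpha$ on $B_r(x)$ by \eqref{decay}. Campanato's characterization of H\"older spaces \cite{Cm} gives $\|Du\|_{C^{1,\alpha-1}(B_{1/4})}\le C$, which proves the theorem.

In the setting of Corollary~\ref{cor}, we get $\int_{B_{\varrho/2}(x)}|D^2u|^q\,dy\le C\varrho^n$. Vitali's covering lemma, applied to the balls $B_{\varrho(x)/10}(x)$, yields
\[
\int_{B_{1/2}\cap\{Du\ne0\}}|D^2u|^q\,dy\le C.
\]
Hence the fields $(|Du|-\epsilon)_+Du/|Du|$ are bounded in $W^{1,q}(B_{1/2})$. They converge uniformly to $Du$ as $\epsilon\to0$, and the corollary follows.\qed

\subsection{Proof of Theorem \ref{thmsharp}}\ \\
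We separate variables, as in the planar constructions of \cite{Ar}; solutions with a similar symmetry in $\mr^4$ are computed numerically in \cite{BDN}. Write $\mr^n=\mr^{n_1}\times\mr^{n_2}$ with $|n_1-n_2|\le1$, and $x=(y,z)$ with $|y|=r\cos\theta$ and $|z|=r\sin\theta$. We seek a solution of degree $\kappa$ with
\[
Du=r^{\kappa-1}g(\theta)\big(\cos\psi(\theta)\,e_r-\sin\psi(\theta)\,e_\theta\big),\qquad g>0.
\]
Put $s=p-1$, $c_0=\frac{n_1-n_2}{n-2}$ and $\ell(\theta)=\frac{\cos2\theta-c_0}{\sin2\theta}$. A direct computation shows that $u=\kappa^{-1}r^\kappa g\cos\psi$ has this gradient and is $p$-harmonic for $0<\theta<\frac\pi2$, provided that $g'/g=(\psi'-\kappa)\tan\psi$ and
\begin{equation}\label{ode}
(\cos^2\psi+s\sin^2\psi)\psi'=s\kappa+(n-p)\cos^2\psi-(n-2)\ell\sin\psi\cos\psi.
\end{equation}
By \eqref{ode}, $\psi'-\kappa$ is a smooth multiple of $\cos\psi$, so the equation for $g$ is regular.

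We first construct a subsolution of \eqref{ode} for $\kappa=1+\alpha$; we may assume that $1+\alpha<\frac72$. The concave function $Q(\sigma)=n-1-\frac{2(n-2)}\sigma-\sigma$ vanishes at $1+\gamma_n$, and $Q(\frac72)\ge\frac1{14}$. Fix $\sigma_0\in(1+\gamma_n,1+\alpha)$, so that $Q>0$ on $[\sigma_0,\frac72]$. Let $\theta_*$ be the zero of $\ell$. For small $\delta>0$, choose a smooth function $\sigma(\theta)\in[\sigma_0,\frac72]$ with
\[
\sigma=\sigma_0\ \text{near }\theta_*,\qquad\sigma=\tfrac72\ \text{for }|\theta-\theta_*|\ge\delta,\qquad|\sigma'\ell|\le\delta.
\]
This is possible because $1/|\ell|$ is not integrable at $\theta_*$. Define $\psi_0\in(0,\pi)$ by $\cot\psi_0=\sigma\ell/2$.

We have $-\ell'=2(1+\ell\cot2\theta)$. Since $|c_0|\le\frac17$, also $|\cot2\theta|\le(7|\ell|+1)/6$, and so $|\ell'|\le2(1.01+2\ell^2)$. It follows that $|\psi_0'|\le1.01\,\sigma$ for $|\theta-\theta_*|\ge\delta$, while $\psi_0'=\sigma+O(\delta)$ elsewhere. For small $\delta$, therefore, $Q(\sigma)+\sigma-\psi_0'\ge c>0$ on $(0,\frac\pi2)$. At $\psi_0$, the right side of \eqref{ode} minus the left side equals
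\[
\big(Q(\sigma)+\sigma-\psi_0'\big)\cos^2\psi_0+s\big(1+\alpha-\cos^2\psi_0-\psi_0'\sin^2\psi_0\big).
\]
The second bracket is bounded, and it equals $1+\alpha-\sigma_0>0$ at $\theta_*$. Hence $\psi_0$ is a strict subsolution for all small $s$.

Fix such an $s$. For small $\epsilon>0$, solve \eqref{ode} with $\psi(\epsilon)=\psi_0(\epsilon)$. If $\kappa=1+\alpha$, the solution stays above $\psi_0$ for $\theta>\epsilon$. If $\kappa=0$, it stays below the constant solution $\frac\pi2$. So for some $\kappa_\epsilon\in(0,1+\alpha]$ it equals $\psi_0$ at $\frac\pi2-\epsilon$. This solution takes values in $(0,\pi)$, because $\psi'>0$ when $\sin\psi=0$. Comparison with linear functions of large slope gives $\psi\le C\theta$ near $0$ and $\pi-\psi\le C(\frac\pi2-\theta)$ near $\frac\pi2$, uniformly in $\epsilon$.

Letting $\epsilon\to0$, we obtain a solution on $(0,\frac\pi2)$ with the same bounds and with parameter $\kappa_p\le1+\alpha$. It crosses $\frac\pi2$, so $\kappa_p>0$. The bounds make $g'/g$ bounded, and thus $|Du|$ is comparable to $r^{\kappa_p-1}$. The subspaces $\{y=0\}$ and $\{z=0\}$ have codimension at least $4$, so a cutoff argument shows that $u\in W^{1,p}_{loc}(\mr^n)$ is $p$-harmonic on all of $\mr^n$. Finally, $u$ is even and $C^1$, so $Du(0)=0$ and $\kappa_p>1$.\qed

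\bibliographystyle{amsplain}
\begin{thebibliography}{99}

\bibitem{Ar} Aronsson, G., \textit{Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$}, Manuscripta Math. \textbf{56} (1986), 135--158.

\bibitem{BDN} Behn, L., Diening, L. and Nowak, S., \textit{On gradient regularity of $p$-harmonic functions and the $C^{p'}$-conjecture}, arXiv:2612.21231.

\bibitem{BC} Beir\~ao da Veiga, H. and Crispo, F., \textit{On the global $W^{2,q}$ regularity for nonlinear $N$-systems of the $p$-Laplacian type in $n$ space variables}, arXiv:1201.2604.

\bibitem{BDG} Bombieri, E., De Giorgi, E. and Giusti, E., \textit{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem{BG} Bombieri, E. and Giusti, E., \textit{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. \textbf{15} (1972), 24--46.

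\bibitem{Ca} Cabr\'e, X., \textit{Regularity of minimizers of semilinear elliptic problems up to dimension 4}, Comm. Pure Appl. Math. \textbf{63} (2010), 1362--1380.

\bibitem{Cm} Campanato, S., \textit{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa \textbf{18} (1964), 137--160.

\bibitem{CMS} Chodosh, O., Mantoulidis, C. and Schulze, F., \textit{Improved generic regularity of codimension-1 minimizing integral currents}, Ars Inven. Anal. (2024).

\bibitem{CM} Cianchi, A. and Maz'ya, V., \textit{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. \textbf{229} (2018), 569--599.

\bibitem{DKM1} De Filippis, C., Kuusi, T. and Mingione, G., \textit{Nonlinear Calder\'on--Zygmund theorems}, arXiv:2612.00590.

\bibitem{DKM2} De Filippis, C., Kuusi, T. and Mingione, G., \textit{Degenerate nonlinear Calder\'on--Zygmund theory}, arXiv:2612.24265.

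\bibitem{Di} DiBenedetto, E., \textit{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{7} (1983), 827--850.

\bibitem{EH} Ecker, K. and Huisken, G., \textit{A Bernstein result for minimal graphs of controlled growth}, J. Differential Geom. \textbf{31} (1990), 397--400.

\bibitem{GT} Gilbarg, D. and Trudinger, N.S., \textit{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{Gi} Giusti, E., \textit{Minimal surfaces and functions of bounded variation}, Birkh\"auser, Basel, 1984.

\bibitem{IM} Iwaniec, T. and Manfredi, J., \textit{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana \textbf{5} (1989), 1--19.

\bibitem{Ju} Juutinen, P., \textit{$p$-harmonic approximation of functions of least gradient}, Indiana Univ. Math. J. \textbf{54} (2005), 1015--1029.

\bibitem{LL} Lee, S.-C. and Lee, T., \textit{The $C^{p'}$-regularity conjecture near $p=2$}, arXiv:2609.09966.

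\bibitem{Le} Lewis, J.L., \textit{Regularity of the derivatives of solutions to certain degenerate elliptic equations}, Indiana Univ. Math. J. \textbf{32} (1983), 849--858.

\bibitem{Li} Lieberman, G.M., \textit{Sharp forms of estimates for subsolutions and supersolutions of quasilinear elliptic equations involving measures}, Comm. Partial Differential Equations \textbf{18} (1993), 1191--1212.

\bibitem{MS} Michael, J.H. and Simon, L., \textit{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{Cp} \textit{Proof of the $C^{p'}$-regularity conjecture}, preprint, arXiv:2612.21067.

\bibitem{Si1} Simon, L., \textit{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. \textbf{26} (1987), 327--335.

\bibitem{Si2} Simon, L., \textit{A general asymptotic decay lemma for elliptic problems}, Handbook of Geometric Analysis, No. 1, International Press, 2008, 381--411.

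\bibitem{Ss} Simons, J., \textit{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\bibitem{To} Tolksdorf, P., \textit{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{Zh} Zhu, J.J., \textit{First stability eigenvalue of singular minimal hypersurfaces in spheres}, Calc. Var. Partial Differential Equations \textbf{57} (2018), Art. 130.

\end{thebibliography}

\end{document}
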